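# On Hilbert's 17th problem with denominators of bounded degree, and hierarchies of fixed degree for polynomial optimization

Claude

*Autonomous unpublished manuscript*

**Abstract.** Known solutions to Hilbert's 17th problem write a nonnegative form as a sum of squares of rational functions with a common denominator. The degree of that denominator must grow with the number of variables. We show that for positive definite forms this growth disappears when the fractions may have different denominators. Every positive definite form, of any degree and in any number of variables, is a sum of squares of rational functions whose denominators have degree eight. The same method gives a Putinar-type Positivstellensatz of fixed degree, and a converging semidefinite hierarchy for polynomial optimization with blocks of fixed size. For forms of degree $2d$ with nondegenerate real zeros, denominators of degree $O(d)$ suffice in every dimension, and this order is optimal. For quartics with degenerate zeros, even a single denominator may need degree linear in the number of variables. We also show that the Artin cones of Ahmadi and Hall are not convex.

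## 1. Introduction

A polynomial optimization problem (POP) asks for the value

$$p^*=\inf\{p(x)\;:\;x\in\mathbb R^n,\ g_1(x)\ge0,\dots,g_m(x)\ge0\},\tag{1}$$

where $p,g_1,\dots,g_m$ are real polynomials. Lower bounds on $p^*$ are commonly obtained by searching for algebraic certificates of positivity built from sums of squares (sos); see [9, 13]. Ahmadi and Hall [2] showed that, for compact feasible sets, certificates of *global* positivity already produce converging hierarchies. Two such certificates are the following.

**Theorem 1.1** (Artin [3]). *Every nonnegative form is a sum of squares of rational functions. Equivalently, it becomes sos after multiplication by a nonzero sos form.*

**Theorem 1.2** (Reznick [15]). *If $f$ is a positive definite form, then $f\cdot(\sum_i x_i^2)^r$ is sos for some $r$.*

The cost of using these theorems is governed by degrees. Lombardi, Perrucci and Roy [12] bound the degrees in Theorem 1.1 by a tower of five exponentials. The exponent in Theorem 1.2 cannot be bounded in terms of the dimension and the degree alone [17]. Quadratic multipliers suffice only in a few small cases [5], and in general some growth is unavoidable.

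**Theorem 1.3** (Blekherman, Gouveia, Pfeiffer [4]). *There are nonnegative quartic polynomials in $n$ variables that have no nonzero sos multiplier of degree at most $2\lfloor n/2\rfloor-4$.*

The forms having a multiplier of a given degree form a closed set, so this lower bound persists for positive definite forms.

Theorem 1.3 concerns a *common* denominator. Hilbert asked only for a sum of squares of rational functions, and these may have different denominators whose complex poles cancel in the sum. We show that this freedom removes the growth entirely. Every positive definite form $f$ of degree $2d$ can be written as

$$f=\sum_{i=1}^N\Big(\frac{g_i}{h_i}\Big)^2,\qquad \deg h_i=8,\quad \deg g_i=d+8.\tag{2}$$

Each $h_i$ is a product of two positive definite quartics from an explicit countable list that does not depend on $f$. The table shows what we prove about the degree of the individual denominators in the worst case.

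| Forms of degree $2d$ in $n$ variables | Upper bound | Lower bound |
|---|---|---|
| positive definite | $8$ | $4$ (quartics, $n=22$) |
| nonnegative, all real zeros nondegenerate | $O(d)$, independent of $n$ | $d/3$ (for $n=3$ and $3\mid d$) |
| nonnegative quartics | not improved here | $(n-7)/3$ (for $n=3k+4$) |

To our knowledge, no upper bound independent of $n$ was known, and earlier lower bounds that grow with $n$ apply only to common denominators.

The closest earlier work is the disjunctive Positivstellensatz of Ahmadi, Dash, Hua and Stellato [1]. They keep the degree fixed by covering the sphere with regions and using one identity on each region. We start from local certificates of the same kind and merge them into a *single* identity. The hierarchy of Lasserre, Toh and Yang [10] also has semidefinite blocks of fixed size, but the degree of its identities grows.

Our proof borrows three ideas.

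- Hindmarsh [8] showed that positivity of all $3\times3$ Pick matrices on an open set forces analyticity. We use the same mechanism: positivity on fractions with few poles already makes a generating function holomorphic.
- We average powers of linear forms over the sphere, as Reznick does in [15].
- We work with bounded fractions, as Putinar and Vasilescu do in [14].

We give no bound on the number $N$ of terms in (2), and we do not improve the degree bounds for common denominators. We do exhibit quartics for which polynomially many fractions of bounded degree suffice, while a common denominator needs degree $\Omega(n)$.

### 1.1. Outline of the paper

Section 2 proves a local-to-global principle (Theorem 2.2), on which the general upper bounds rest. Section 3 deduces (2), a Positivstellensatz and a hierarchy for POPs, and gives the example just mentioned. Section 4 treats forms with zeros and proves the lower bounds in the table. Section 5 answers Open Problem 2 of [2]. Section 6 lists open problems.

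### 1.2. Notation and basic definitions

We assume $n\ge2$. We write $H_{n,k}$ for the real forms of degree $k$ in $n$ variables and $\Sigma_{n,2k}$ for the cone of sos forms of degree $2k$. A form with a positive definite Gram matrix, such as $|x|^{2k}$, lies in the interior of $\Sigma_{n,2k}$. The unit sphere is $\mathbb S$, and for $a\in\mathbb S$ we put

$$t_a(x)=\langle a,x\rangle^2/|x|^2 .$$

A point $a\in\mathbb S$ is a *nondegenerate zero* of a form $F$ if $F(a)=0$, $\nabla F(a)=0$, and $\nabla^2F(a)$ is positive definite on $a^\perp$.

The *degree* of a rational function is the larger of the degrees of its numerator and denominator. Suppose $f\in H_{n,2d}$ equals $\sum(g_i/h_i)^2$. Leading terms of squares cannot cancel, so $\deg g_i\le\deg h_i+d$. Keeping the leading forms of the terms where equality holds gives a representation by forms, with denominators of no larger degree.

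The *Artin cone* $A^r_{n,2d}$ of [2] consists of the $f\in H_{n,2d}$ such that $qf$ is sos for some nonzero $q\in\Sigma_{n,2r}$. It is closed, since $q$ can be normalized to lie in a compact set.

## 2. Merging local certificates of positivity into one identity

Let $\Omega=\mathbb C\setminus[1,\infty)$ and $\Theta=\mathbb S\times\Omega$. To $\theta=(a,z)\in\Theta$ we attach the positive definite real quartic form

$$h_\theta(x)=\big|\,|x|^2-z\langle a,x\rangle^2\big|^2=|x|^4\,|1-zt_a(x)|^2 .$$

Fix any dense subset $\Theta_0\subseteq\Theta$. Let $\mathcal S$ be the convex cone of finite sums of fractions

$$\frac{\sigma}{h_\theta^2h_\eta^2},\qquad \sigma\in\Sigma_{n,16},\quad\theta,\eta\in\Theta_0 .$$

Every element of $\mathcal S$ is a sum of squares of fractions with denominators of degree eight, and $1\in\mathcal S$.

**Lemma 2.1.** *For each compact $B\subseteq\Theta$ there is a constant $c$ such that $c\|g\|\,h_\theta^2h_\eta^2\pm g\in\Sigma_{n,16}$ for all $g\in H_{n,16}$ and all $\theta,\eta\in B$.*

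*Proof.* If $z$ is not real, $h_\theta$ is a positive definite quadratic form in the two quantities $|x|^2$ and $\langle a,x\rangle^2$. If $z$ is real, $h_\theta$ is the square of a positive definite quadratic form in $x$. In both cases $h_\theta-\delta|x|^4$ is sos for some $\delta>0$. Hence $h_\theta^2h_\eta^2$ lies in the interior of $\Sigma_{n,16}$. Its distance to the boundary is continuous in $(\theta,\eta)$, so it is bounded away from zero on $B\times B$. ∎

The next theorem is our main tool. The function $1-t_a$ vanishes on the sphere only at $\pm a$, so hypothesis (3) should be read as a certificate that $f$ is positive near $a$.

**Theorem 2.2.** *Let $U$ be a finite-dimensional real vector space of rational functions in $x$, and let $\mathcal K\subseteq U$ be a convex cone. Let $u$ be an interior point of $\mathcal K$ such that $u(1-t_a)\in\mathcal K$ for all $a\in\mathbb S$. Let $f\in U$, and suppose that for each $a\in\mathbb S$ there is $C>0$ with*

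$$f+Cu(1-t_a)\in\operatorname{int}\mathcal K.\tag{3}$$

*Then $f$ is a finite sum $\sum_ip_i\sigma_i$ with $p_i\in\mathcal K$ and $\sigma_i\in\mathcal S$.*

*Proof.* Condition (3) is open in $a$ and is preserved when $C$ increases. By compactness of $\mathbb S$, there are $C,\varepsilon>0$ such that

$$f-\varepsilon u+Cu(1-t_a)\in\mathcal K\qquad\text{for all }a\in\mathbb S.\tag{4}$$

*Step 1: a separating functional.* Let $\mathcal C$ be the cone of finite sums $\sum p_i\sigma_i$ as in the statement, and let $W$ be its linear span. Let $p\in U$ and $\psi=g/(h_\theta^2h_\eta^2)$, with $g\in H_{n,16}$ and $\theta,\eta\in\Theta_0$. Choose $c_1$ with $c_1u\pm p\in\mathcal K$. By Lemma 2.1, choose $c_2$ with $c_2\pm\psi\in\mathcal S$. Then

$$2(c_1c_2u\pm p\psi)=(c_1u+p)(c_2\pm\psi)+(c_1u-p)(c_2\mp\psi)\in\mathcal C.$$

Such products $p\psi$ span $W$, so $u$ is an algebraic interior point of $\mathcal C$ in $W$.

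Assume that $f\notin\mathcal C$. The separation theorem for convex sets with an algebraic interior point gives a linear functional $L$ on $W$ with

$$L\ge0\text{ on }\mathcal C,\qquad L(u)=1,\qquad L(f)\le0 .$$

We extend $L$ complex-linearly. For fixed $p\in U$ and compact $B\subseteq\Theta$, the identity above and Lemma 2.1 give a constant $c$ such that

$$\Big|L\Big(\frac{p\,g}{h_\theta^2h_\eta^2}\Big)\Big|\le c\|g\|\qquad\text{for all }\theta,\eta\in B\cap\Theta_0\tag{5}$$

and all complex forms $g$ of degree $16$.

*Step 2: differentiation under $L$.* Fix $p\in U$. For $\theta\in\Theta_0$ and a complex form $g$ of degree eight, put $\Lambda_\theta(g/h_\theta^2)=L(pg/h_\theta^2)$. Since

$$\frac g{h_\theta^2}-\frac g{h_\eta^2}=\frac{g\,(h_\eta^2-h_\theta^2)}{h_\theta^2h_\eta^2},$$

estimate (5) shows that this value is locally Lipschitz in $\theta$. We extend it by continuity to all $\theta\in\Theta$. The functional $\Lambda_\theta$ depends linearly on $p$, is real on real fractions, and satisfies $\Lambda_\theta(1)=L(p)$. If $p\in\mathcal K$, it is nonnegative on fractions $g/h_\theta^2$ with $g$ sos.

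Now let $\psi_\theta=g_\theta/h_\theta$, where $g_\theta$ is a complex quartic form depending smoothly on $\theta$. In real local coordinates on $\Theta$, Taylor's theorem gives

$$\psi_\eta-\psi_\theta-(\eta-\theta)\cdot\nabla_\theta\psi_\theta=\frac{r_{\theta,\eta}}{h_\theta^2h_\eta^2}.$$

Here $r_{\theta,\eta}$ is a form of degree $16$, and $\|r_{\theta,\eta}\|=O(|\eta-\theta|^2)$ locally uniformly. By (5),

$$\Lambda_\eta(\psi_\eta)-\Lambda_\theta(\psi_\theta)-(\eta-\theta)\cdot\Lambda_\theta(\nabla_\theta\psi_\theta)=O(|\eta-\theta|^2).$$

This holds first for $\theta,\eta\in\Theta_0$ and then, by continuity, for all $\theta,\eta$. Thus $\theta\mapsto\Lambda_\theta(\psi_\theta)$ is continuously differentiable, and

$$\nabla_\theta\big[\Lambda_\theta(\psi_\theta)\big]=\Lambda_\theta(\nabla_\theta\psi_\theta).\tag{6}$$

*Step 3: moments of every order.* We apply (6) to

$$R_\theta=\frac1{1-zt_a}=\frac{|x|^2\big(|x|^2-\bar z\langle a,x\rangle^2\big)}{h_\theta}.$$

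Since $\partial R_\theta/\partial\bar z=0$, the function $\Phi_p(a,z)=\Lambda_\theta(R_\theta)$ is holomorphic in $z\in\Omega$. Write

$$\Phi_p(a,z)=\sum_{k\ge0}m_k(p,a)\,z^k\qquad(|z|<1).$$

The coefficient $m_k(p,a)$ is linear in $p$ and continuous in $a$, and $m_0(p,a)=L(p)$. It stands in for $L(p\,t_a^k)$, which need not be defined. The identity $zt_aR_\theta=R_\theta-1$ gives

$$m_k(ut_a,a)=m_{k+1}(u,a).\tag{7}$$

We claim that

$$m_k(p,a)\ge0\qquad\text{for all }p\in\mathcal K,\ a\in\mathbb S,\ k\ge0.\tag{8}$$

Indeed, $\operatorname{Im}(zR_\theta)=(\operatorname{Im}z)\,|x|^4h_\theta/h_\theta^2$, and $|x|^4h_\theta$ is sos. So $\operatorname{Im}(z\Phi_p)$ is a nonnegative multiple of $\operatorname{Im}z$. Consider

$$\Gamma(\zeta)=-\zeta^{-1}\Phi_p(a,1/\zeta).$$

This function is holomorphic on $\mathbb C\setminus[0,1]$, real on $\mathbb R\setminus[0,1]$, and $O(1/|\zeta|)$ at infinity. It has nonnegative imaginary part in the upper half-plane. By Nevanlinna's representation theorem [6, Chapter II], such a function equals $\int(t-\zeta)^{-1}d\mu(t)$ for a finite nonnegative measure $\mu$ on $[0,1]$. Expanding at infinity gives $m_k(p,a)=\int t^k\,d\mu\ge0$.

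*Step 4: averaging over the sphere.* Let $da$ be the invariant probability measure on $\mathbb S$. Define $\kappa_0=1$ and $\kappa_{k+1}=\kappa_k\frac{2k+1}{2k+n}$. We claim that

$$\int_{\mathbb S}m_k(p,a)\,da=\kappa_k\,L(p)\qquad\text{for all }p\in U.\tag{9}$$

Fix $z$, and consider the following tangent vector field on $\mathbb S$, with $x$ as a parameter:

$$X(a)=\frac{\langle a,x\rangle\big(x-\langle a,x\rangle a\big)}{|x|^2}\,R_\theta .$$

Put $s=\langle a,x\rangle/|x|$, so that $t:=t_a=s^2$ and $X=sR_\theta\nabla s$. On the sphere, $|\nabla s|^2=1-s^2$ and $\Delta s=-(n-1)s$. Therefore

$$\operatorname{div}X=(1-nt)R_\theta+2t(1-t)zR_\theta^2 .$$

Using $ztR_\theta=R_\theta-1$ and $\partial_zR_\theta=tR_\theta^2$, this becomes

$$z\operatorname{div}X=zR_\theta+(2-n)(R_\theta-1)+2z(z-1)\,\partial_zR_\theta .$$

Each component of $X$ is a quartic form divided by $h_\theta$. By (6), $\Lambda_\theta(X)$ is a $C^1$ tangent vector field on $\mathbb S$ with divergence $\Lambda_\theta(\operatorname{div}X)$. This divergence integrates to zero. Hence $M(z)=\int\Phi_p(a,z)\,da=\sum M_kz^k$ satisfies

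$$zM+(2-n)\big(M-L(p)\big)+2z(z-1)M'=0 .$$

The coefficient of $z^{k+1}$ reads $(2k+1)M_k=(2k+n)M_{k+1}$. Since $M_0=L(p)$, this proves (9).

*Step 5: conclusion.* Apply (8) to the element in (4), integrate over $a$, and use (7) and (9):

$$0\le\kappa_k\big(L(f)-\varepsilon\big)+C(\kappa_k-\kappa_{k+1})=\kappa_k\Big(L(f)-\varepsilon+\frac{C(n-1)}{2k+n}\Big).$$

Dividing by $\kappa_k$ and letting $k\to\infty$ gives $L(f)\ge\varepsilon$. This contradicts $L(f)\le0$. ∎

## 3. Denominators of degree eight and a semidefinite programming-based hierarchy

### 3.1. Positive definite forms

The next lemma supplies the local certificates. Its case $j=0$ is a variant of the local Positivstellensatz in [1]. The case $j=1$ is needed in Section 4.

**Lemma 3.1.** *Let $F\in H_{n,2e}$, $a\in\mathbb S$ and $v=1-t_a$. Suppose that either $j=0$ and $F(a)>0$, or $j=1$ and $a$ is a nondegenerate zero of $F$. Assume $e\ge j+1$. Then for all small $\varepsilon>0$ and all large $C$, the forms*

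$$F-\varepsilon|x|^{2e}v^j+C|x|^{2e}v^{j+1}\qquad\text{and}\qquad C|x|^{2e}v^j\pm F$$

*are sos.*

*Proof.* After a rotation, $a=(1,0,\dots,0)$. Write $x=(x_1,y)$, so that $|x|^{2e}v^j=|y|^{2j}|x|^{2e-2j}$. We use Gram matrices indexed by the monomials of degree $e$ whose degree in $y$ is at least $j$.

The form $|x|^{2e}v^j$ has a positive definite diagonal Gram matrix. The form $|x|^{2e}v^{j+1}$ has a diagonal Gram matrix that vanishes on the monomials of $y$-degree $j$ and is positive on all the others.

Every monomial of $F$ has $y$-degree at least $2j$, so $F$ also has a Gram matrix in this basis. Its block on the monomials of $y$-degree $j$ is $F(a)$ if $j=0$, and half the Hessian on $a^\perp$ if $j=1$. This block is positive definite. The first claim follows by taking a Schur complement, and the second is immediate. ∎

**Theorem 3.2.** *Every positive definite form $f\in H_{n,2d}$ is a finite sum*

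$$f=\sum_i\Big(\frac{g_i}{h_{\theta_i}h_{\eta_i}}\Big)^2,\qquad g_i\in H_{n,d+8},\quad\theta_i,\eta_i\in\Theta_0 .$$

*Proof.* We may assume $d\ge1$. Apply Theorem 2.2 with $U=H_{n,2d}$, $\mathcal K=\Sigma_{n,2d}$ and $u=|x|^{2d}$. Hypothesis (3) is Lemma 3.1 with $j=0$. ∎

### 3.2. A Positivstellensatz and a hierarchy of fixed degree

**Theorem 3.3.** *Let $f,g_1,\dots,g_m\in H_{n,2d}$ with $d\ge1$. Suppose that $f(a)>0$ at every $a\in\mathbb S$ where all $g_i(a)\ge0$. Then*

$$f=\sum_{\theta,\eta}\frac{\sigma_{0,\theta,\eta}+\sum_{i=1}^m\sigma_{i,\theta,\eta}\,g_i}{h_\theta^2h_\eta^2},$$

*where the sum runs over finitely many pairs in $\Theta_0$, with $\sigma_{0,\theta,\eta}\in\Sigma_{n,2d+16}$ and $\sigma_{i,\theta,\eta}\in\Sigma_{n,16}$ for $i\ge1$.*

*Proof.* Take $U$ and $u$ as before, and let $\mathcal K=\Sigma_{n,2d}+\sum_i\mathbb R_{\ge0}\,g_i$. If $f(a)>0$, then (3) holds by Lemma 3.1. Otherwise $g_i(a)<0$ for some $i$, so $(f-\lambda g_i)(a)>0$ for some $\lambda>0$. Lemma 3.1 applied to $f-\lambda g_i$ again gives (3). ∎

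Now consider (1), and assume that its feasible set lies in the ball of radius $\varrho$ about the origin. Let $2d\ge2$ bound the degrees of the data. Let $\tilde p,\tilde g_i$ be the homogenizations of degree $2d$ in the variables $(x_0,x)$, and put

$$\tilde g_{m+1}=(\varrho^2x_0^2-|x|^2)(x_0^2+|x|^2)^{d-1}.$$

Fix a sequence $\theta_1,\theta_2,\dots$ that is dense in the parameter space $\Theta$ for $n+1$ variables.

**Corollary 3.4.** *Let $l_r$ be the supremum of all $\gamma$ for which there is an identity*

$$\tilde p-\gamma x_0^{2d}=\sum_{1\le j\le k\le r}\frac{\sigma_{0jk}+\sum_{i=1}^{m+1}\sigma_{ijk}\,\tilde g_i}{h_{\theta_j}^2h_{\theta_k}^2}\tag{10}$$

*with $\sigma_{0jk}\in\Sigma_{n+1,2d+16}$ and $\sigma_{ijk}\in\Sigma_{n+1,16}$ for $i\ge1$. Then $l_r\le p^*$, the sequence $l_r$ is nondecreasing, and $l_r\to p^*$.*

*Proof.* The denominators are positive, so evaluating (10) at feasible points gives $l_r\le p^*$. Monotonicity is clear.

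Let $\gamma<p^*$. A nonzero point with $\tilde g_{m+1}\ge0$ has $x_0\neq0$. So $\tilde p-\gamma x_0^{2d}$ is positive at every nonzero point where all $\tilde g_i\ge0$. Theorem 3.3 then gives (10) for some $r$. ∎

**Remark 3.5.** Identity (10) is linear in $\gamma$ and in the Gram matrices. Each level is therefore one semidefinite program, and the bisection of [2] is not needed. The program has $(m+2)r(r+1)/2$ blocks, each of size at most $\binom{n+d+8}{n}$ whatever the level. Denominators need not be cleared, because (10) can be imposed by evaluation at generic points, one more than the number of unknowns. The identity is also linear in $p$, so it can constrain an unknown polynomial.

### 3.3. An example in which few fractions suffice

Let $n\geq 7$ be odd. Put $b_j=x_j^2-x_j$ and $y_j=x_1+\dots+x_j-n/2$, and consider the knapsack quartic

$$F=y_n^2-\tfrac1{20}+\lambda\sum_{j=1}^nb_j^2 .$$

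**Proposition 3.6.** *For large $\lambda$, the polynomial $F$ is a sum of $n^{O(1)}$ squares of rational functions of degree $O(1)$. On the other hand, every nonzero sos polynomial $q$ for which $qF$ is sos has degree at least $n-5$.*

The denominators below are adapted to the example and are not taken from the list $h_\theta$.

*Proof.* For the lower bound we use the functional of Grigoriev [7]; see also [11]. It is a linear functional $\ell$ on polynomials of degree at most $n-1$. It has $\ell(1)=1$, is nonnegative on squares, and vanishes on multiples of $y_n$ and of each $b_j$.

Suppose $\deg q\le n-7$. For small $c\in\mathbb R^n$, the difference $F(x+c)-F(x)$ is a cubic with coefficients $O(|c|)$. Modulo the $b_j$, each monomial $w$ of degree at most three satisfies $w\equiv w^2$ and $1-w\equiv(1-w)^2$. Hence

$$0\le\ell\big((qF)(x+c)\big)\le\big(-\tfrac1{20}+O(|c|)\big)\,\ell\big(q(x+c)\big).$$

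It follows that $\ell(q(x+c))=0$ for all small $c$. As a polynomial in $c$, this expression has the same leading form as $q$, so $q=0$. Since $\deg q$ is even, the lower bound follows.

For the upper bound, write $A\preceq B$ if $B-A$ is a sum of $n^{O(1)}$ squares of rational functions of degree $O(1)$. Let $\delta=1/50$, and put

$$\rho(t)=\frac1{t^2+\delta},\qquad\Psi(t)=\sum_{k=-M}^M\rho(t+k).$$

Expanding $\rho(t)(t^2+\delta-\frac1{10})^2\succeq0$ gives

$$y_n^2\succeq\tfrac9{50}-\tfrac1{100}\rho(y_n)\succeq\tfrac9{50}-\tfrac1{100}\Psi(y_n).$$

Since $y_0$ is a half-integer, $\Psi(y_0)\le\pi^2<10$. So it suffices to show that $\Psi(y_n)-\Psi(y_0)\preceq1+\lambda'\sum b_j^2$ for some $\lambda'$.

Newton interpolation gives

$$\rho(t+x)=(1-x)\rho(t)+x\rho(t+1)+(x^2-x)\,\omega(t,x),$$

where

$$\omega(t,x)=\delta^{-1/2}\operatorname{Im}\frac1{(t-i\sqrt\delta)(t+1-i\sqrt\delta)(t+x-i\sqrt\delta)}.$$

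Summing over $k$ and telescoping,

$$\Psi(y_j)-\Psi(y_{j-1})=x_j\big(\rho(y_{j-1}+M+1)-\rho(y_{j-1}-M)\big)+\sum_{k=-M}^Mb_j\,\omega(y_{j-1}+k,x_j).$$

The identity $(t^2+\delta)((t+k)^2+\delta)=(t(t+k)+\delta)^2+\delta k^2$ shows that $\rho(t+k)\preceq(t^2+\delta)/(\delta k^2)$. So the first term on the right is

$$\preceq\frac{(1+x_j^2)(y_{j-1}^2+\delta)}{\delta M^2}\preceq\frac{O(n^3)}{M^2}\Big(1+\sum_ib_i^2\Big).$$

Choose $M=O(n^2)$ so that these terms contribute at most $\frac12(1+\sum b_i^2)$ in total.

Finally, $\omega^2\preceq\delta^{-1}\rho(t)\rho(t+1)\rho(t+x)\preceq\delta^{-4}$. Hence $b_j\omega\preceq\epsilon\delta^{-4}+b_j^2/(4\epsilon)$ for every $\epsilon>0$. Choose $\epsilon$ so that the $n(2M+1)$ constants $\epsilon\delta^{-4}$ add up to $\frac12$. Summing over $j$ completes the proof. ∎

## 4. Forms with real zeros

### 4.1. Nondegenerate zeros

**Theorem 4.1.** *There is an absolute constant $c$ with the following property. If $f\in H_{n,2d}$ is nonnegative and all its zeros on $\mathbb S$ are nondegenerate, then $f$ is a sum of squares of rational functions of degree at most $cd$.*

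*Proof.* We may assume $d\ge2$. Put

$$\hat f=\frac f{|x|^{2d}},\qquad G=\frac{|\nabla f|^2}{|x|^{4d-2}},\qquad u=G+\frac{\hat f^2}G .$$

In this proof, $A\preceq B$ means that $B-A$ is a sum of squares of rational functions of degree at most $c'd$. Each relation below is obtained from sos forms of degree $O(d)$ by taking sums, together with an absolutely bounded number of products and of inversions $1/\sigma=\sigma/\sigma^2$. So one absolute constant $c'$ serves throughout. For instance, $u\pm2\hat f=(G\pm\hat f)^2/G$ gives $\pm2\hat f\preceq u$.

Fix $a\in\mathbb S$ and let $v=1-t_a$. Let $w=1$ if $f(a)>0$, and $w=v$ if $f(a)=0$. In the first case $\nabla f(a)\ne0$ by Euler's identity. In the second case $a$ is a nondegenerate zero of $|\nabla f|^2$, whose Hessian at $a$ is $2(\nabla^2f(a))^2$.

Lemma 3.1 therefore applies to both $f$ and $|\nabla f|^2$. It gives constants $\varepsilon,C,C'>0$ such that, with $D=G+Cvw$,

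$$\varepsilon w-Cvw\preceq\hat f,\qquad\pm\hat f\preceq Cw,\qquad\varepsilon w\preceq D\preceq C'w .$$

Let $\chi=G/D$. Then

$$0\preceq\chi\preceq1,\qquad1-\chi=\frac{Cvw}D\preceq\frac C\varepsilon\,v,\qquad\frac G{C'}\preceq w\chi\preceq\frac G\varepsilon .$$

Consequently, for some $C_1>0$,

$$\hat f=\hat f\chi+\hat f(1-\chi)\succeq\varepsilon w\chi-Cvw\chi-\tfrac12u(1-\chi)\succeq\frac\varepsilon{C'}G-C_1vu.\tag{11}$$

Multiplying the two relations $\pm\hat f\preceq(C/\varepsilon)D$ gives $\hat f^2\preceq(C/\varepsilon)^2D^2$. Also $1-\chi^2\preceq2(C/\varepsilon)v$. Hence, for some $C_2>0$,

$$u=G+G\,\frac{\hat f^2}{D^2}+(1-\chi^2)\frac{\hat f^2}G\preceq C_2(G+vu).\tag{12}$$

Combining (11) and (12), we get $\hat f+C_3u(1-t_a)\succeq\varepsilon'u$ for some $C_3,\varepsilon'>0$.

Let $U$ be the span of $\hat f$ and all the functions $ut_a$. It is finite-dimensional and contains $u$. Let $\mathcal K=\{p\in U:p\succeq0\}$. Since $\pm2\hat f\preceq u$ and $\pm ut_a\preceq u$, the point $u$ is interior to $\mathcal K$. We have just verified (3) for $\hat f$. Theorem 2.2 writes $\hat f$ as a sum of squares of rational functions of degree at most $c'd+8$. Multiplying by the sos form $|x|^{2d}$ finishes the proof. ∎

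The linear dependence on $d$ is necessary.

**Proposition 4.2.** *For each $k\ge1$ there is a nonnegative ternary form of degree $6k$, with only nondegenerate zeros, such that every representation as a sum of squares of rational functions has a denominator of degree at least $k$.*

*Proof.* Robinson's nonnegative ternary sextic $Q$ has exactly ten real projective zeros. They are nondegenerate and lie on no cubic; see [16]. Choose coordinates in which all ten lie in the open square $(-1,1)^2$ of the chart $x_3=1$.

Let $T_k$ be the Chebyshev polynomial, and let $f$ be the homogenization of $Q(T_k(x_1),T_k(x_2),1)$. The zeros of $f$ are nondegenerate. They form ten grids of size $k\times k$, one above each zero of $Q$.

Let $g/h$ be a nonzero term of a representation by forms, so that $\deg g=\deg h+3k$. Since $g^2\le fh^2$, the form $g$ vanishes on the grids. Write

$$g(x_1,x_2,1)=\sum_{0\le i,j<k}x_1^ix_2^j\,g_{ij}\big(T_k(x_1),T_k(x_2)\big),\qquad k\deg g_{ij}\le\deg g .$$

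The monomials $x_1^ix_2^j$ are linearly independent on each grid, so every $g_{ij}$ vanishes at the ten zeros of $Q$. Some $g_{ij}$ is nonzero and thus has degree at least four. Hence $\deg g\ge4k$ and $\deg h\ge k$. ∎

### 4.2. Degenerate zeros

Without a hypothesis on the zeros, no bound can be independent of $n$. Our example encodes the fact that a positive definite binary form has no real linear factor.

Let $P$ and $B$ be binary forms in $(X,Y)$, of degrees $k$ and $2k-1$, with indeterminate coefficients. Let $s=(s_0,s_1)$ and $e$ be further variables, and put

$$\ell=s_1X-s_0Y,\qquad E=(X^2+Y^2)^k .$$

Fix a Euclidean norm on $H_{2,2k}$ that dominates the maximum norm on the unit circle. Define the quartic form

$$f=\|\ell B-P^2-e^2E\|^2-e^4\tag{13}$$

in the $n=3k+4$ variables $(s,P,B,e)$.

**Theorem 4.3.** *The quartic (13) is nonnegative. Every representation of it as a sum of squares of rational functions has a denominator of degree at least $k-1$.*

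*Proof.* For real values of the variables, $\ell$ has a zero on the unit circle. There $|\ell B-P^2-e^2E|\ge e^2$, so $f\ge0$.

We will construct a complex point $\xi$, depending on $e$, such that $f(\xi)=-e^4$ while every real polynomial of degree at most $k$ has a real leading coefficient at $\xi$.

*Step 1: a parametrization.* Let $T$ be a binary form of degree $k-1$ with indeterminate coefficients. Consider

$$\mathcal A=\mathbb R(s)[T,e,\rho]\big/\big(\rho^2+e^2E(s)\big).$$

Give $e$ and $\rho$ *order* one, and give $s$ and $T$ order zero. The part of $\mathcal A$ of order $j\ge1$ is free over $\mathbb R(s)[T]$ with basis $e^j$, $\rho e^{j-1}$.

For $\nu=0,1$, let $Q_0=(X/s_0)^k$ and $Q_1=(Y/s_1)^k$, so that $Q_\nu(s)=1$. Define a homomorphism $\varphi_\nu:\mathbb R[s,P,B,e]\to\mathcal A$ that fixes $s$ and $e$ and sends

$$P\mapsto\ell T+\rho Q_\nu,\qquad B\mapsto\ell T^2+2\rho TQ_\nu+e^2\,\frac{E-E(s)Q_\nu^2}\ell .$$

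The last numerator vanishes at $(X,Y)=s$, so it is divisible by $\ell$. All coefficients in these formulas lie in $\mathbb R[s,1/s_\nu]$. A direct check shows that $\varphi_\nu(\ell B-P^2-e^2E)=0$.

*Step 2: lowest-order terms.* Let $g$ be a real polynomial of degree at most $k$ with $\varphi_0(g)\ne0$. Write the lowest-order part of $\varphi_0(g)$ as

$$e^jA_0(s,T)+\rho e^{j-1}A_1(s,T),$$

with $A_1=0$ if $j=0$. We claim that $A_1=0$ in all cases.

The map $\varphi_1$ is $\varphi_0$ followed by the substitution $T\mapsto T+\rho(Q_1-Q_0)/\ell$. This substitution does not change lowest-order parts. Therefore

$$A_1\in\mathbb R[s,T,1/s_0]\cap\mathbb R[s,T,1/s_1]=\mathbb R[s,T].$$

Now give $s_0,s_1,e$ *weight* one, the coefficients of $T$ weight zero, and $\rho$ weight $k+1$. The defining relation of $\mathcal A$ is homogeneous for this weight, and $\varphi_0$ sends every variable to an element of weight one. So every term of $\varphi_0(g)$ has weight at most $k$. Since $A_1$ is a polynomial, every term of $\rho e^{j-1}A_1$ has weight at least $k+1$. This proves the claim.

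*Step 3: conclusion.* Let $K=\mathbb R(s,T)\big(\sqrt{E(s)}\big)$, which is a formally real field. Substituting $\rho=ie\sqrt{E(s)}$ into $\varphi_0$ defines a point $\xi\in K(i)[e]^n$ with $f(\xi)=-e^4$. By Step 2, if $g$ is real of degree at most $k$ and $g(\xi)\neq0$, then the lowest coefficient of $g(\xi)$ lies in $K$.

To deal with polynomials that vanish at $\xi$, embed $\mathbb R(x)$ in the iterated Laurent series field $K(i)((e))((\tau_1))\cdots((\tau_n))$ by $x\mapsto\xi+\tau$. By Taylor's formula, the leading coefficient of a nonzero polynomial $g$ is a rational multiple of the lowest coefficient of some nonzero derivative $\partial^\alpha g(\xi)$. So it lies in $K$ whenever $\deg g\le k$. The leading coefficient of $f$ is $-1$.

Suppose $f=\sum(g_i/h_i)^2$ with all $g_i,h_i$ nonzero and of degree at most $k$. The leading coefficients of the terms are nonzero squares in $K$, so they cannot cancel. Then $-1$ is a sum of squares in $K$, which is impossible.

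Hence some $g_i$ or $h_i$ has degree at least $k+1$. Since $\deg g_i\le\deg h_i+2$, the theorem follows. ∎

**Corollary 4.4.** *Some positive definite quartic form in $22$ variables is not a sum of squares of rational functions with denominators of degree at most three.*

*Proof.* Suppose a quartic has such a representation by forms, written in lowest terms. The fractions are bounded on the sphere, so no denominator has an irreducible factor that changes sign. Each denominator is thus a constant or an irreducible quadratic.

Group together the terms with proportional denominators. By unique factorization, each group sums to a polynomial, and this polynomial lies in $A^2_{22,4}$. So the quartic lies in the convex hull of $A^2_{22,4}$. This hull is closed, because $A^2_{22,4}$ is a closed cone of nonnegative forms.

If the corollary were false, the hull would contain every nonnegative quartic. Since $\sigma/q=\sigma q/q^2$, every nonnegative quartic would then have a representation with denominators of degree at most four. This contradicts Theorem 4.3 with $k=6$. ∎

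## 5. The Artin cones are not convex

Ahmadi and Hall [2, Open Problem 2] asked whether $A^r_{n,2d}$ is always convex, and noted that the answer was unknown already for $r=1$. The answer is negative at every level. The proof uses the classical notion of a bad point, at which every multiplier must vanish; see [16].

**Theorem 5.1.** *Let $r\ge1$, $n\ge4$ and $d\ge4r+3$. Then some sum of elements of $A^1_{n,2d}$ lies outside $A^r_{n,2d}$. In particular, $A^r_{n,2d}$ is not convex.*

*Proof.* The Motzkin form

$$\mathsf M(y)=y_1^4y_2^2+y_1^2y_2^4+y_3^6-3y_1^2y_2^2y_3^2$$

is not sos, but $(y_1^2+y_2^2)\mathsf M$ is [16].

Choose points $a_1,\dots,a_J\in\mathbb S$ and a basis $\lambda_1,\dots,\lambda_J$ of $H_{n,r}$ with $\lambda_i(a_j)=\delta_{ij}$. For each $j$, let $y^{(j)}$ be a triple of independent linear forms vanishing at $a_j$. Then

$$f_j=\mathsf M(y^{(j)})\,\lambda_j^8\,|x|^{2(d-4r-3)}\in A^1_{n,2d}\subseteq A^r_{n,2d}.$$

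Let $f=\sum_jf_j$. For $i\ne j$, the form $f_i$ vanishes to order at least eight at $a_j$. So the lowest-order Taylor term of $f$ at $a_j$ is $\mathsf M(y^{(j)})$.

Suppose $qf$ is sos with $q\in\Sigma_{n,2r}$. The lowest-order term of a sum of squares is sos, so $q(a_j)=0$ for every $j$. Every square in $q$ then vanishes at all the $a_j$, which forces $q=0$. ∎

## 6. Future research directions and open problems

The proof of Theorem 2.2 uses a separation argument and gives no convergence rate for Corollary 3.4. A quantitative version would allow a comparison with the rates in [1]. Proposition 3.6 suggests that choosing the denominators adaptively may matter more than their number in the worst case. We close with two specific questions.

**Open problem 1.** What is the smallest constant that can replace eight in Theorem 3.2, if arbitrary denominators are allowed? By Corollary 4.4 it is at least four.

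**Open problem 2.** Is every nonnegative form of degree $2d$ in $n$ variables a sum of squares of rational functions of degree polynomial in $n$ and $d$? Theorems 3.2 and 4.1 settle this unless the form has a degenerate real zero. Theorem 4.3 shows that in the remaining case the bound must grow at least linearly in $n$.
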